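\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\Obar}{\overline{\Oc}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Types and components of local deformation rings]{Types and components of local deformation rings for $GL_n$ when $l\neq p$}
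\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F/\QQ_p$ be finite and let $l\neq p$ be prime. For every mod $l$ representation of $G_F$, of any dimension, we determine which inertial types (monodromy included) and which conductors occur among its lifts. This extends to $GL_n$ the classification of Carayol and Livn\'e. We also classify the irreducible components of the framed deformation ring when $l$ is banal, and the connected components of its generic fibre when $l$ is quasi-banal. A four-dimensional example shows that the first of these classifications fails for general $l$.
\end{abstract}
\maketitle

\section{Introduction}

Fix distinct primes $p$ and $l$, a finite extension $F/\QQ_p$ with residue field of order $q$, and a continuous representation
\[\rhobar:G_F\to GL_n(\FF),\qquad \FF=\overline{\FF}_l.\]
Changing the level of an automorphic form raises two questions about the framed deformation ring $R^\square(\rhobar)$. Which inertial types occur among the lifts of $\rhobar$, and which lifts lie on a common component? For $n=2$ and $l$ odd, the answers can be read off from the equations found by Shotton \cite{Sho16}. Here we answer the first question for all $n$, $l$ and $\rhobar$, and the second for a large class of types.

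Both questions reduce to the case in which $\rhobar$ is given by matrices $\Phi$ and $\Sigma$, with $\Sigma$ unipotent and $\Phi\Sigma\Phi^{-1}=\Sigma^q$. Such a $\rhobar$ has a \emph{multisegment} $\mf(\rhobar)=\sum_i[\alpha_i,j_i]$, which records the sizes $j_i$ of the Jordan blocks of $\Sigma$, each with an eigenvalue $\alpha_i$ of $\Phi$. Multisegments are partially ordered by explicit rank inequalities. A lift $\rho$ has a \emph{refined type}, which is a multiset of triples $(\of,k,a)$, one for each indecomposable summand of its Frobenius-semisimplification. Here $\of$ is an orbit of $\zeta\mapsto\zeta^q$ on the eigenvalues of $\Sigma$, the integer $k$ is the size of a Jordan block, and $a\in\FF^\times$ is the reduction of an eigenvalue of $\Phi^{|\of|}$. Forgetting the $a$ gives the inertial type. Our first result is theorem \ref{thm:exist}:

\begin{theorem*}
The representation $\rhobar$ has a lift of refined type $\tf$ if and only if $\tf$ can be divided into groups $G_1,\dots,G_r$, and elements $\alpha_i\in\FF^\times$ can be chosen, in such a way that no orbit occurs twice in a group, $a=\alpha_i^{|\of|}$ for all $(\of,k,a)\in G_i$, and
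\[\mf(\rhobar)\leq\sum_{i=1}^r\Big[\alpha_i,\ \sum_{(\of,k,a)\in G_i}|\of|\,k\Big].\]
\end{theorem*}

In particular, the answer does not depend on the unipotent part of $\Phi$, although the representations $\rhobar$ with a given multisegment can have moduli. We deduce that the conductors of the lifts of any $\rhobar$ fill an explicit interval (corollary \ref{cor:conductor}). Together with \cite{BLGGT}, the theorem also determines the types at split places away from $l$ of the automorphic lifts of a polarized mod $l$ representation, under the usual global hypotheses (corollary \ref{cor:global}).

Let $R^\square(\rhobar,\tf)$ be the reduced quotient of $R^\square(\rhobar)$ given by the closure of the lifts of refined type $\tf$. Call a type \emph{principal} if all its orbits are singletons. Our second result is theorem \ref{thm:components}:

\begin{theorem*}
If $\tf$ is principal and all of its triples with $k\geq2$ have the same orbit, then $R^\square(\rhobar,\tf)$ is zero or a domain. Two lifts of principal type lie on the same connected component of $\Spec R^\square(\rhobar)[1/l]$ if and only if their semisimplifications have the same refined type.
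\end{theorem*}

This classifies the irreducible components for every $\rhobar$ when $l$ is \emph{banal}, that is, prime to $\#GL_n(\FF_q)$. It classifies the connected components when $l$ is \emph{quasi-banal}, by which we mean that $l$ is banal, or that $l>n$ and $q\equiv1\bmod l$. The hypothesis on the triples with $k\geq2$ cannot be dropped: proposition \ref{prop:example} gives two components of the same refined type for $n=4$. We do not determine the components of non-principal type.

For $n=2$, the possible types and conductors were classified by Carayol \cite{Car} and Livn\'e \cite{Liv}, and realised globally by Diamond and Taylor \cite{DT}. For general $n$, the results of \cite{Gee} and \cite{BLGGT} reduce the global problem to the local one solved here. Locally, minimally ramified lifts were constructed in \cite{CHT}, and certain components were studied for trivial $\rhobar$ in \cite{Tay}. The irreducible components of the moduli space of pairs $(\Phi,\Sigma)$ are known by work of Helm (see \cite{Sho18}), and its completions at sufficiently general points are computed in \cite{Sho18,Sho22}. Our questions amount to asking which components pass through an arbitrary point, and with how many branches. Sempliner and Yang \cite{SY} have recently obtained Cohen--Macaulayness results for this space by categorical methods, which we do not use. When $l=p$, the components of $R^\square(\rhobar)$ were determined in \cite{BIP}.

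Our proofs are local. In the spirit of \cite{Lus}, we present a representation as a quotient of two lattices stable under a $q$-difference operator. Refining the lattices to chains gives schemes $Z_w$ indexed by the extended affine Weyl group. They are affine, mixed characteristic analogues of the components of $\widetilde{\mathfrak g}\times_{\mathfrak g}\widetilde{\mathfrak g}$, which were studied by Bezrukavnikov and Riche \cite{BR} and used as local models by Breuil, Hellmann and Schraen \cite{BHS}. We borrow from \cite{BR} the idea of building $Z_w$ one simple reflection at a time. This gives its points. Grothendieck's connectedness theorem then reduces the counting of its branches to codimension two, where we make a tangent space calculation.

Section \ref{sec:prelim} contains preliminaries, and section \ref{sec:types} defines multisegments and refined types. In section \ref{sec:main} we state the main theorems and deduce them from the results of the last two sections. Section \ref{sec:calc} constructs the $Z_w$ and computes their points, and section \ref{sec:conn} contains the connectedness arguments.

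\section{Preliminaries}\label{sec:prelim}

\subsection{Fields and Galois groups.}
We allow $l=2$. Let $E$ be any finite extension of $W(\FF)[1/l]$ containing the $(q^{n!}-1)$th roots of unity. Write $\Oc$ and $\Obar$ for the rings of integers of $E$ and $\Ebar$. Let $e$ be the order of $q$ in $\FF^\times$. A \emph{class} in $\FF^\times$ or $\Ebar^\times$ is a coset of $q^\ZZ$.

Let $\tilde P_F$ be the kernel of the maximal pro-$l$ quotient of the inertia group $I_F$. The group $G_F/\tilde P_F$ is topologically generated by a generator $\sigma$ of $I_F/\tilde P_F$ and a Frobenius element $\phi$, with $\phi\sigma\phi^{-1}=\sigma^q$. We call a representation \emph{strictly tame} if it is trivial on $\tilde P_F$. Lifts of such representations are again strictly tame.

\subsection{Deformation rings.}\label{sec:def}
For an irreducible representation $\theta$ of $\tilde P_F$, let $G_\theta\subset G_F$ be its stabiliser. Then $G_\theta/\tilde P_F$ has a presentation as above, with $q$ replaced by $q_\theta=q^{[G_F:G_\theta I_F]}$. It acts on the multiplicity space $\rhobar_\theta$ of $\theta$ in $\rhobar$. We recall the following from \cite[corollary 2.4.13]{CHT} and \cite[lemma 2.3]{Sho18}.

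\begin{lemma}\label{lem:tame}
Deformations of $\rhobar$ correspond to tuples of deformations of the $\rhobar_\theta$, where $\theta$ runs over conjugacy classes. The ring $R^\square(\rhobar)$ is a power series ring over the completed tensor product of the $R^\square(\rhobar_\theta)$.
\end{lemma}

Let $\psi(t)=qt+\cdots\in\Oc[t]$. A \emph{module} over an $\Oc$-algebra $A$ will mean a finite projective $A$-module with an endomorphism $t$ and an automorphism $\Phi$ such that $\Phi t=\psi(t)\Phi$. Let $X$ be the scheme of module structures on $A^n$. Unless we say otherwise,
\[\psi(t)=(1+t)^q-1,\]
so that a strictly tame representation is a module with $t=\sigma-1$. Then $R^\square(\rhobar)$ is the completed local ring of $X$ at $\rhobar$. Where $1+t$ is invertible, $X$ is a reduced, $\Oc$-flat local complete intersection of relative dimension $n^2$ (\cite[theorem 2.5]{Sho18} and its proof). We will also make auxiliary use of $\psi(t)=qt$.

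\begin{lemma}\label{lem:split}
Let $M$ be a module over a complete noetherian local $\Oc$-algebra $A$ with residue field $\FF$, with $t$ residually nilpotent. For a class $c$, let $M_c$ be the summand on which the residual eigenvalues of $\Phi$ lie in $c$. Then $M_c$ is stable under $t$.
\end{lemma}
\begin{proof}
We may assume that $A$ is artinian, so that some $t^N$ kills $M$. The map $A[t]/(t^N)\otimes M\to M$ intertwines $\psi\otimes\Phi$ with $\Phi$, and the eigenvalues of the substitution $\psi$ on $A[t]/(t^N)$ are powers of $q$.
\end{proof}

\subsection{Connectedness.}
Let $Z$ be of finite type over $\Oc$ or over $\Ebar$. By a \emph{closed point} we mean an $\FF$-point in the first case and an $\Ebar$-point in the second. We write $\widehat Z_y$ for the spectrum of the completed local ring at a closed point $y$.

Say that $Z$ is \emph{unibranch} at a point if the normalisation has exactly one geometric point above it. This is a constructible condition, so it holds at any point in whose closure the unibranch closed points are dense. By excellence, $Z$ is unibranch at a closed point $y$ if and only if $\widehat Z_y$ is irreducible. Moreover, a point lying on two components of $\widehat Z_y$ maps to a point of $Z$, of no larger codimension, at which $Z$ is not unibranch.

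Call the spectrum of a complete noetherian local ring \emph{well connected} if it is equidimensional and any two components are joined by a chain of components, with consecutive members meeting in codimension one. Grothendieck's theorem \cite[XIII, 2.1]{SGA2} says that a subscheme of codimension $k$ defined by $k$ equations in a well connected scheme is well connected.

\begin{lemma}\label{lem:proper}
Let $S$ be the spectrum of a complete noetherian local ring, and suppose that $S=S_1\cup S_2$ for proper closed subsets $S_i$. Let $\pi:Y\to S$ be proper and surjective with connected closed fibre, and suppose that no irreducible component of $Y$ maps into $S_1\cap S_2$. Then for some closed point $y$ of $Y$, the complement of the preimage of $S_1\cap S_2$ in $\widehat Y_y$ is disconnected.
\end{lemma}
\begin{proof}
Let $Y_i$ be the union of the components that map into $S_i$. The $Y_i$ are non-empty and cover $Y$. By properness both meet the closed fibre, so they have a closed point in common. Any such point will do.
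\end{proof}

\begin{lemma}\label{lem:fixed}
Let $\Phi$ be an endomorphism, with a single eigenvalue $\alpha$, of a finite-dimensional vector space over an algebraically closed field $\Bbbk$. Let $\Omega$ be a connected closed subset of a partial flag variety, stable under the group $1+(\Phi-\alpha)\Bbbk[\Phi]$. Then the $\Phi$-stable flags in $\Omega$ form a connected set.
\end{lemma}
\begin{proof}
They are the fixed points of a connected unipotent group on a connected projective variety. Such a set is connected by \cite{Hor}; see also \cite[\S2]{Fog}.
\end{proof}

It follows that, for any $\Phi$, the stable complete flags with a given sequence of eigenvalues form a connected set.

\section{Types}\label{sec:types}

\subsection{Multisegments.}
Let $M$ be a module over $\FF$ or $\Ebar$ with $t$ nilpotent. The dimension of
\[U_j(M)=\ker t^j/(\ker t^{j-1}+t\ker t^{j+1})\]
is the number of Jordan blocks of size $j$. The \emph{multisegment} $\mf(M)$ is the formal sum of symbols $[\alpha,j]$, where $\alpha$ runs over the eigenvalues of $\Phi$ on $U_j(M)$, with multiplicity. We put $[\alpha,0]=0$. For $\mf=\sum_h[\alpha_h,j_h]$ let
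\[r_{\beta,i}(\mf)=\#\{(h,a): i\leq a<j_h,\ \alpha_hq^a=\beta\}.\]
These numbers determine $\mf$, and $r_{\beta,i}(\mf(M))$ is the multiplicity of $\beta$ as an eigenvalue of $\Phi$ on $t^iM$.

\begin{definition}
We write $\mf\leq\mf'$ if $r_{\beta,i}(\mf)\leq r_{\beta,i}(\mf')$ for all $\beta$ and all $i\geq0$, with equality for $i=0$.
\end{definition}

A module over $\FF$ is \emph{separated} if the $\alpha_h$ in its multisegment lie in distinct classes.

\subsection{Refined types.}\label{sec:refined}
Let $M$ be the module over $\Ebar$ attached to a strictly tame lift $\rho$. The eigenvalues of $\sigma$ are roots of unity of $l$-power order, and they fall into orbits under $\zeta\mapsto\zeta^q$. If $\zeta$ lies in the orbit $\of$, then $\Phi^{|\of|}$ acts on the generalised eigenspace $M_\zeta$. It also acts on $U_k(M_\zeta)$, formed using $\sigma-\zeta$ in place of $t$. Its characteristic polynomial $P_{\of,k}$ there does not depend on $\zeta\in\of$.

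\begin{definition}
The \emph{refined type} of $\rho$ is the multiset of triples $(\of,k,a)$, where $a\in\FF^\times$ runs over the roots of the reduction of $P_{\of,k}$. The underlying multiset of pairs $(\of,k)$ is the \emph{inertial type}; it is equivalent to the isomorphism class of $\rho|_{I_F}$. The \emph{length} of a pair or triple is $|\of|k$.
\end{definition}

For general $\rhobar$, these notions are applied to each $\rhobar_\theta$.

We will use the following cyclic modules. Put $f_\of=\prod_{\zeta\in\of}(1+t-\zeta)$ and let $f=\prod_\of f_\of^{k_\of}$. For a unit $u$ of $A[t]/(f)$, define
\[M(f,u)=A[t]/(f),\qquad \Phi(g)=u\cdot g(\psi(t)).\]
Over $\Obar$, its refined type consists of the triples $(\of,k_\of,\alpha^{|\of|})$ with $k_\of>0$, where $\alpha=\bar u(0)$. Its reduction has multisegment $[\alpha,\deg f]$. Conversely, suppose that $\mf(\overline M)=[\alpha,j]$. Every lift of $\overline M$ to $\Obar$ is cyclic by Nakayama's lemma, so is of the form $M(f,u)$, and every $f$ of degree $j$ occurs.

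\subsection{Deformation rings with fixed type.}\label{sec:fixed}
For an inertial type $\tau$, let $X_\tau\subset X_E$ be the locus on which $\sigma$ lies in the corresponding conjugacy class. For a given $\sigma$ the possible $\Phi$ form a torsor under its centraliser, so $X_\tau$ is geometrically irreducible of dimension $n^2$. The coefficients of the $P_{\of,k}$ give a map from $X_\tau$ to an affine space $A_\tau$. Let
\[C_\tau\subset X\times A_\tau\]
be the closure of its graph. As $P_{\of,k}$ divides the characteristic polynomial of $\Phi^{|\of|}$, the map $C_\tau\to X$ is finite. It is birational onto a component of $X$.

A refinement $\tf$ of $\tau$ is an $\FF$-point of $A_\tau$. Lifts of $\rhobar$ of refined type $\tf$ are the $\Obar$-points of $C_\tau$ that reduce to $y=(\rhobar,\tf)$ and have generic point in $X_\tau$. Since $C_\tau$ is integral and flat, such lifts exist if and only if $y\in C_\tau$, and they are then dense in $\widehat C_{\tau,y}$. So $\Spec R^\square(\rhobar,\tf)$ is the image of $\widehat C_{\tau,y}$, and the two schemes have the same set of irreducible components. Every irreducible component of $\Spec R^\square(\rhobar)$ belongs to exactly one $\tf$.

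Now let $\tau_0$ be a multiset of $n$ roots of unity of $l$-power order, each satisfying $\zeta^q=\zeta$. The locus in $X_E$ on which $\sigma$ has eigenvalues $\tau_0$ is open and closed, and so is Cohen--Macaulay. Define $U_{\tau_0}$ from this locus in the same way, using the characteristic polynomials of $\Phi$ on the spaces $M_\zeta$. It is finite over $X$. The reduction of the point of $U_{\tau_0}$ given by a lift $\rho$ records $\rhobar$ and the refined type of $\rho^{ss}$.

\section{The main theorems}\label{sec:main}

\subsection{Existence of lifts.}

\begin{theorem}\label{thm:exist}
Let $\rhobar$ be strictly tame. It has a lift of refined type $\tf$ if and only if there are a partition of $\tf$ into groups $G_1,\dots,G_r$, of total lengths $\mu_1,\dots,\mu_r$, and elements $\alpha_i\in\FF^\times$, such that:
\begin{enumerate}
\item no orbit occurs twice in the same group;
\item $a=\alpha_i^{|\of|}$ for every $(\of,k,a)\in G_i$;
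\item $\mf(\rhobar)\leq\sum_i[\alpha_i,\mu_i]$.
\end{enumerate}
\end{theorem}
\begin{proof}
For \emph{unipotent} types, whose only orbit is $\{1\}$, this is proposition \ref{prop:unip} below. We deduce the general case.

For $\mu=(\mu_1,\dots,\mu_r)$ with sum $n$, the locus in $X_\FF$ on which $t$ is nilpotent of Jordan type $\mu$ is irreducible of dimension $n^2$. The separated modules form a dense open subset of it. Let $S_\mu\subset X_\FF\times\GG_m^r$ be the closure of the set of $(M,\alpha)$ with $M$ separated and $\mf(M)=\sum[\alpha_i,\mu_i]$. It is finite over $X_\FF$.

Each partition of the inertial type $\tau$ satisfying (1) gives a finite map $S_\mu\to X\times A_\tau$, by the rule in (2). We claim that $C_{\tau,\FF}$ is the union of the images of these maps. By lemma \ref{lem:split}, the lifts of a separated module are the direct sums of lifts of its cyclic summands. So section \ref{sec:refined} shows that the two closed sets have the same separated points. These are dense in each $S_\mu$ by definition. They are dense in $C_{\tau,\FF}$ because it has pure dimension $n^2$ and is finite over the locus where $t$ is nilpotent. This proves the claim.

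Apply the claim to the unipotent type $\tau$ with lengths $\mu$. As $S_\mu$ is stable under permuting indices with equal $\mu_i$, it is the full preimage of $C_{\tau,\FF}$. By proposition \ref{prop:unip},
\[S_\mu(\FF)=\Big\{(M,\alpha):\mf(M)\leq\sum_i[\alpha_i,\mu_i]\Big\}.\]
The theorem now follows from the claim for general $\tau$.
\end{proof}

In the next corollary $\rhobar$ is arbitrary and $a(\cdot)$ is the Artin conductor. Let $d_\alpha$ be the multiplicity in $\rhobar^{ss}$ of the unramified character sending $\phi$ to $\alpha$.

\begin{corollary}\label{cor:conductor}
As $\rho$ runs over the lifts of $\rhobar$, the difference $a(\rho)-a(\rhobar)$ takes exactly the integer values from $0$ to
\[\dim\rhobar^{I_F}-\sum_{\alpha\in\FF^\times}\max(0,\ d_\alpha-d_{\alpha/q}).\]
\end{corollary}
\begin{proof}
The Swan conductors of $\rho$ and $\rhobar$ agree, so the difference is $\dim\rhobar^{I_F}-\dim\rho^{I_F}\geq0$. By lemma \ref{lem:tame} we may assume that $\rhobar$ is strictly tame. Then $\dim\rho^{I_F}$ is the number of triples with orbit $\{1\}$. Write $h$ for the sum in the statement.

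Any other orbit has size divisible by $e$, so its triples contribute nothing to the differences $d_\alpha-d_{\alpha/q}$. A triple $(\{1\},j,\beta)$ contributes $1$ at $\alpha=\beta$ and $-1$ at $\alpha=\beta q^j$. Hence $\dim\rho^{I_F}\geq h$.

Conversely, start with $\mf(\rhobar)$, viewed as a unipotent refined type. It has $\dim\rhobar^{I_F}$ triples. Let $\of$ be the orbit of a primitive $l$th root of unity, which has size $e$. Allow two moves:
\begin{itemize}
\item replace $[\beta,j]+[\beta q^j,j']$ by $[\beta,j+j']$;
\item if $e\mid j$, replace $[\beta,j]$ by the triple $(\of,j/e,\beta^e)$.
\end{itemize}
Every type so obtained occurs, by theorem \ref{thm:exist} with one triple in each group. Each move lowers the number of unipotent triples by one. When no move is possible, no cancellation occurs among the contributions above, so this number is $h$.
\end{proof}

For the global application we use the terminology of \cite{BLGGT}. Let $K$ be an imaginary CM field and let $l>2(n+1)$, with $\zeta_l\notin K$. Let $S$ be a finite set of finite places of $K^+$ that split in $K$, containing those above $l$, and choose a place $\tilde v$ above each $v\in S$. Let $\chi$ be an algebraic character of $G_{K^+}$, and let $(\bar r,\bar\chi)$ be an $n$-dimensional polarized mod $l$ representation of $G_K$, unramified outside $S$. Assume that it is potentially diagonalizably automorphic, that $\bar r|_{G_{K(\zeta_l)}}$ is irreducible, and that $\bar r|_{G_{K_{\tilde v}}}$ has a potentially diagonalizable lift with regular Hodge--Tate weights for each $v\mid l$.

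\begin{corollary}\label{cor:global}
Choose an inertial type $\tau_v$ at $\tilde v$ for each $v\in S$ not dividing $l$. The following are equivalent.
\begin{enumerate}
\item There is a regular algebraic, cuspidal, polarized automorphic representation of $GL_n(\mathbb{A}_K)$, unramified outside $S$, whose Galois representation lifts $\bar r$ and has type $\tau_v$ at each such $\tilde v$.
\item Each $\tau_v$ has a refinement satisfying the conditions of theorem \ref{thm:exist}, for every $\theta$.
\end{enumerate}
\end{corollary}
\begin{proof}
Necessity is clear. Conversely, choose a component of type $\tau_v$ of each local deformation ring, and a $\overline{\ZZ}_l$-point lying on it and on no other. Under our hypotheses, \cite[theorem 4.4.1]{BLGGT} gives an automorphic lift, unramified outside $S$, that shares a component with any prescribed local lift at each $\tilde v\nmid l$. Its local components are generic, so its restriction at $\tilde v$ lies on only one component \cite[lemma 1.3.2]{BLGGT}. Every lift lies on a component of its own type, so this restriction has type $\tau_v$.
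\end{proof}

\subsection{Components.}

\begin{theorem}\label{thm:components}
Let $\rhobar$ be strictly tame.
\begin{enumerate}
\item Let $\tf$ be principal, and suppose that all of its triples with $k\geq2$ have the same orbit. Then $R^\square(\rhobar,\tf)$ is zero or a domain.
\item Two lifts of principal type lie on the same connected component of $\Spec R^\square(\rhobar)[1/l]$ if and only if their semisimplifications have the same refined type.
\end{enumerate}
\end{theorem}
\begin{proof}
By section \ref{sec:fixed}, part (1) says that $\widehat C_{\tau,y}$ is irreducible. The open and closed part of $\Spec R^\square(\rhobar)[1/l]$ on which $\sigma$ has eigenvalues $\tau_0$ is the disjoint union of the schemes $\widehat U_{\tau_0,y}[1/l]$, for $y$ above $\rhobar$. Part (2) says that each of these is connected. Both statements are proved in proposition \ref{prop:add}.
\end{proof}

\begin{corollary}
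Let $\rhobar$ be arbitrary. If $l$ is banal, the irreducible components of $\Spec R^\square(\rhobar)$ are indexed by the tuples of multisegments $(\mf_\theta)_\theta$ with $\mf_\theta\geq\mf(\rhobar_\theta)$. If $l$ is quasi-banal, the connected components of its generic fibre are indexed by the refined types of the semisimplified lifts.
\end{corollary}
\begin{proof}
An orbit of size $d$ in a lift of $\rhobar_\theta$ consists of $(q_\theta^d-1)$th roots of unity, and $q_\theta^d=q^i$ with $i\leq n$. So for banal $l$ the only orbit is $\{1\}$. If $q\equiv1\bmod l$ then $d$ is a power of $l$, and so $d=1$ when $l>n$. Thus theorems \ref{thm:exist} and \ref{thm:components} give the result for each $\rhobar_\theta$. They hold for every $E$, so the components are geometric, and the components of the completed tensor product in lemma \ref{lem:tame} are their products \cite[lemma 3.3]{BLGHT}.
\end{proof}

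\begin{proposition}\label{prop:example}
Let $l$ be odd with $q\equiv1\bmod l$, and let $\zeta$ be a primitive $l$th root of unity. Let $\tf=\{(\{1\},2,1),(\{\zeta\},2,1)\}$. There is a four-dimensional $\rhobar$ for which $R^\square(\rhobar,\tf)$ has at least two minimal primes.
\end{proposition}
\begin{proof}
Choose $c_1,c_2\in\Oc$ with distinct reductions. Let $\rhobar$ act on $\FF[x,y]/(x^2,y^2)$ by
\[\sigma=(1+x)(1+y),\qquad \Phi=(1+\bar c_1x)(1+\bar c_2y).\]
Put $M_i=M(t^2,1+c_it)$ and $N_i=M(t(1+t-\zeta),1+c_it)$. These two modules have the same reduction, and $N_1\otimes M_2$ and $M_1\otimes N_2$ are lifts of $\rhobar$ of refined type $\tf$.

Let $B$ be the completed local ring of $C_\tau$ at $(\rhobar,\tf)$. Let $a_1,a_\zeta\in B$ be the roots of the two linear polynomials $P_{\of,2}$, and put $\delta=(a_\zeta-a_1)/(\zeta-1)\in B[1/l]$. It takes the values $c_1$ and $c_2$ at our two lifts.

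Let $g=a_1+\delta t$. For any lift of type $\tf$, the operator $\Phi-g$ maps each generalised eigenspace of $\sigma$ into its eigenline, and $\Phi-qg$ kills that line. Hence $(\Phi-qg)(\Phi-g)=0$ over $B[1/l]$. Apply this to the basis vector $1$ and take the coefficient of $xy$. We obtain a quadratic polynomial over $B$ that has $\delta$ as a root and reduces to $2(T-\bar c_1)(T-\bar c_2)$. By Hensel's lemma it has two roots in $B$, whose difference is a unit. So $\Spec B[1/l]$ is the disjoint union of the two loci on which $\delta$ equals one of them, and both are non-empty.
\end{proof}

\section{Calculations}\label{sec:calc}

In this section $\psi$ is arbitrary and $\Bbbk$ denotes $\FF$ or $\Ebar$. We assume that $n\geq2$, since for $n=1$ the unipotent $C_\tau$ is $\GG_m$.

\subsection{Lattice chains.}
Let $V=A((t))^n$, with basis $\eb_1,\dots,\eb_n$, and set $\eb_{j+n}=t\eb_j$. For $\gamma\in GL_n(A[[t]])$ let $\Phi=\gamma\circ\psi$, where $\psi$ acts on coordinates by substitution. A \emph{chain} is a decreasing sequence of lattices $L=(L_j)_{j\in\ZZ}$ with $L_{j+n}=tL_j$ and with successive quotients locally free of rank one. If $L$ is $\Phi$-stable, let $x_j(L)$ be the eigenvalue of $\Phi$ on $L_{j-1}/L_j$. Then $x(L)$ is a point of
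\[T=\{(x_j)_{j\in\ZZ}:x_{j+n}=qx_j\}\cong\GG_m^n.\]

Let $W\supset S_n$ be the group of permutations $w$ of $\ZZ$ with $w(j+n)=w(j)+n$. It has simple reflections $s_i$, for $i\in\ZZ/n$, and a Bruhat order. It acts on $T$ by $(xw)_j=x_{w(j)}$. Let $L^w_i$ be the lattice spanned by the $\eb_{w(j)}$ with $j>i$. Over a field, every pair of chains is isomorphic to $(L^1,L^v)$ for a unique $v\in W$, called its \emph{position}.

Let $\Bc$ classify pairs $(\gamma,L)$ with $L$ stable and $L_0=A[[t]]^n$. Let $\Yc$ classify triples $(\gamma,L,L')$, where $(\gamma,L)\in\Bc$ and $L'$ is another stable chain. In any given argument $L'$ lies in a bounded part of the affine flag variety, so only $\gamma$ modulo a large power $t^N$ matters. We fix such a bounded part and such an $N$, and regard $\gamma$ as a point of $G=GL_n(A[t]/(t^N))$. Our schemes are then of finite type, and $\Bc$ is smooth and irreducible of relative dimension $D=n^2N$.

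Over $\Bbbk$, let $\Yc_v$ be the locus where $(L,L')$ has position $v$. The group $G$ acts on it by change of basis, transitively on the pairs $(L,L')$. The stabiliser $H_v$ of $(L^1,L^v)$ is the product of the diagonal torus and a connected normal unipotent subgroup. Since $\psi$ fixes $L^1$ and $L^v$, these chains are $\Phi$-stable exactly when $\gamma\in H_v$. Therefore:
\begin{itemize}
\item $\Yc_v$ is irreducible of dimension $D$;
\item $x(L):\Yc_v\to T$ is smooth and surjective, with irreducible fibres;
\item $x(L')=x(L)v$ on $\Yc_v$.
\end{itemize}
We call $(\operatorname{diag}(x_1,\dots,x_n),L^1,L^v)$ the \emph{diagonal point} attached to $(x,v)$.

\begin{definition}
Let $Z_w\subset\Yc$ be the closure of the locus of position $w$ in $\Yc_E$.
\end{definition}

The scheme $Z_w$ is integral and $\Oc$-flat of relative dimension $D$. On it we have $x(L')=x(L)w$, and the position is at most $w$. If $w$ has length zero, then $L'$ is a renumbering of $L$ and $Z_w\cong\Bc$.

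\subsection{Simple reflections.}
Suppose that $s=s_i$ and $ws>w$. Over $Z_w$ we have the rank two bundle $Q=L'_{i-1}/L'_{i+1}$. Its projective bundle classifies chains $L''$ that agree with $L'$ at all indices not congruent to $i$. Let $Y_{w,s}$ be the closed subscheme defined by
\[(\Phi-x_{i+1}(L'))L'_{i-1}\subset L''_i.\]
This is locally one equation, since $\Phi-x_{i+1}(L')$ kills the line $L'_i/L'_{i+1}$. Over a field it says that $L''$ is stable and $x(L'')=x(L')s$.

\begin{lemma}\label{lem:flop}
The scheme $Y_{w,s}$ is irreducible, and forgetting $L'$ maps it properly onto $Z_{ws}$.
\end{lemma}
\begin{proof}
The map $Y_{w,s}\to Z_w$ is an isomorphism away from the locus $\Delta$ where $\Phi$ is scalar on $Q$. We show that $\Delta$ has codimension at least two. On $\Delta$ the point $x'=x(L')$ lies in the hypersurface $x'_i=x'_{i+1}$. So the special fibre of $\Delta$ has dimension at most $D-1$, as required.

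In the generic fibre we consider each $\Yc_v$ with $v\leq w$. If $v\neq w$, then $x'$ is also fixed by $w^{-1}v$, which is neither $1$ nor $s$. Since $q$ has infinite order, only $1$ and $s$ fix the hypersurface pointwise. So $x'$ is confined to a subset of codimension at least two in $T$. If $v=w$, then $w(i)<w(i+1)$, so $H_w$ maps onto a Borel subgroup of $GL(Q)$. The scalars have codimension two in this subgroup.

As $Y_{w,s}$ is a divisor in a $\PP^1$-bundle, none of its components lies over $\Delta$. Hence it is irreducible. At its generic point $L''\neq L'$, so $(L,L'')$ has position $ws$, and $L'$ is determined by $L''$. Its image is therefore a closed subset of $Z_{ws}$ of full dimension.
\end{proof}

If $s\in S_n$ and $sw>w$, the same construction and proof apply with the roles of $L$ and $L'$ exchanged, since modifying $L$ then leaves $L_0$ fixed.

\begin{proposition}\label{prop:points}
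\begin{enumerate}
\item There is a set $A_w\subset T(\Bbbk)\times W$, independent of $\psi$, such that a point of $\Yc_v(\Bbbk)$ lies in $Z_w$ if and only if $(x(L),v)\in A_w$.
\item If $ws>w$, the fibres of $Y_{w,s}\to Z_{ws}$ over $\Bbbk$-points are connected.
\item If $ws<w$ and $xws=xw$, then $(x,v)\in A_w$ implies $(x,vs)\in A_w$. If $s\in S_n$, $sw<w$ and $xs=x$, then $(x,v)\in A_w$ implies $(x,sv)\in A_w$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is clear in length zero. Assume it for $w$, and let $ws>w$. Take $y=(\gamma,L,L'')\in\Yc_v(\Bbbk)$ and put $x=x(L)$. Let $\PP$ be the line of chains that differ from $L''$ only at indices congruent to $i$, and let $v_0=\min(v,vs)$. One point $L^\flat$ of $\PP$ has position $v_0$ relative to $L$, and all the others have position $v_0s$. As $\Phi$ preserves positions, $L^\flat$ is stable.

By lemma \ref{lem:flop}, $y$ lies in $Z_{ws}$ if and only if its fibre is non-empty. That fibre is the set of stable $L'\in\PP$ with $x(L')=xvs$ and $(\gamma,L,L')\in Z_w$.

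Suppose first that $xvs\neq xv$. Then $\PP$ has exactly two stable points, and $L'$ must be the one other than $L''$. One of the two is $L^\flat$, so $L'$ has position $vs$. Thus $y\in Z_{ws}$ if and only if $(x,vs)\in A_w$, and the fibre is then a point.

Suppose next that $xvs=xv$, so that the condition on $x(L')$ is automatic. We claim that $(x,v_0s)\in A_w$ implies $(x,v_0)\in A_w$. Indeed, at the diagonal point the whole line is stable, and $Z_w$ is closed. Thus $y\in Z_{ws}$ if and only if $(x,v_0)\in A_w$. The fibre is then either $\{L^\flat\}$ or the whole stable locus of $\PP$, which is a point or a line.

This proves (1) and (2). In the second case the criterion is unchanged when $v$ is replaced by $vs$, which gives the first half of (3). The second half follows in the same way by modifying $L$.
\end{proof}

\subsection{Unipotent types.}\label{sec:unip}
Let $\tau$ be the unipotent type with lengths $\mu_1,\dots,\mu_r$. Let $\widetilde C\subset X\times\GG_m^r$ be the closure of the set of $(M,\alpha)$ over $\Ebar$ with $t$ nilpotent and $\mf(M)=\sum[\alpha_i,\mu_i]$. It is finite and surjective over $C_\tau$, and the permutations of indices with equal $\mu_i$ act transitively on the fibres.

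Fix $\alpha\in(\Bbbk^\times)^r$. List the $n$ pairs
\[(\alpha_i,\mu_i)\quad\text{and}\quad(\alpha_iq^a,0)\quad(1\leq a<\mu_i)\]
as $(x_1,\nu_1),\dots,(x_n,\nu_n)$, in an order in which equal $x_j$ are adjacent. Define $w_\nu\in W$ by $w_\nu(j)=j+n\nu_j$ for $1\leq j\leq n$. Choose $w\in w_\nu S_n$ so that equal values among $(xw)_1,\dots,(xw)_n$ are adjacent. The stabilisers $S'$ of $x$ and $S''$ of $xw$ in $S_n$ are then generated by simple reflections.

Replace $w$ by the longest element of $S'wS''$. This reorders the list without changing $x$ or $xw$. By proposition \ref{prop:points}(3), the set of $v$ with $(x,v)\in A_w$ is now a union of double cosets $S'vS''$.

Let $Z^\nu$ be the image of $Z_w$ under the proper map $(\gamma,L,L')\mapsto(\gamma,L'_0,x(L))$. On $Z^\nu$ we have $L'_0\subset L_0$, and $L_0/L'_0$ is a module of rank $n$.

\begin{lemma}\label{lem:spherical}
Suppose that $\gamma(0)$ has eigenvalues $x_1,\dots,x_n$, and that $L'_0\subset L_0$ is a stable lattice over $\Bbbk$. Whether $(\gamma,L'_0,x)$ lies in $Z^\nu$ depends only on $\mf(L_0/L'_0)$, and not on $\psi$. If it does, its fibre in $Z_w$ is connected.
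\end{lemma}
\begin{proof}
Suppose that $L_0$ and $L'_0$ are extended to stable chains with $x(L)=x$, in position $v\in w_{\nu'}S_n$. Filtering $t^i(L_0/L'_0)$ by $L$ shows that
\[\mf(L_0/L'_0)=\sum_j[x_j,\nu'_j].\]
So the multisegment determines $\nu'$ up to $S'$. In particular it determines the eigenvalues of $\Phi$ on $L'_0/tL'_0$, and so whether $L'$ can be chosen with $x(L')=xw$. For any such choice, it determines the double coset $S'vS''$. By proposition \ref{prop:points}(1), either all of these pairs of chains lie in $Z_w$ or none does, and the multisegment decides which. They form a connected set by lemma \ref{lem:fixed}.
\end{proof}

\begin{lemma}\label{lem:retract}
The scheme $\widetilde C$ is a retract of an open subscheme of $Z^\nu$.
\end{lemma}
\begin{proof}
Take the open subscheme on which $\eb_1,\dots,\eb_n$ is a basis of $L_0/L'_0$. This quotient, together with the $x_j$ for which $\nu_j>0$, gives a map $g$ to $\widetilde C$.

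In the other direction, for a module $M=A^n$ with $t$ nilpotent and for $\alpha'\in\GG_m^r(A)$, put
\[f(M,\alpha')=\big(\Phi_M,\ \ker(A[[t]]^n\to M),\ x'\big).\]
Here $\Phi_M$ is a constant matrix, and $x'$ is formed from $\alpha'$ as $x$ was from $\alpha$. Clearly $gf$ is the identity. It remains to see that $f$ maps $\widetilde C$ into $Z^\nu$.

Consider the triples $(\gamma,L'_0,x')$ over $\Ebar$ for which $\gamma(0)$ has eigenvalues $x'_1,\dots,x'_n$ and $\mf(L_0/L'_0)=\sum[x'_j,\nu_j]$. The group $G$ is transitive on the possible $L'_0$. For $L'_0=L^w_0$, the element $\gamma$ runs over its stabiliser. This is a connected group whose reductive quotient is a product of general linear groups, and $x'$ is an ordering of the eigenvalues in each factor. So these triples form an irreducible set of dimension $D$. It contains the image of $\Yc_w$, which also has dimension $D$, and hence it lies in $Z^\nu$. It also contains the image under $f$ of a dense subset of $\widetilde C$.
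\end{proof}

\begin{proposition}\label{prop:unip}
A pair $(M,\alpha)$ over $\FF$, with $t$ nilpotent, lies in $\widetilde C$ if and only if $\mf(M)\leq\mf'$, where $\mf'=\sum[\alpha_i,\mu_i]$.
\end{proposition}
\begin{proof}
A point of $\widetilde C(\FF)$ lifts to a module $\widetilde M$ over $\Obar$ whose generic multisegment reduces to $\mf'$. The space $t^iM$ is contained in the reduction of the saturation of $t^i\widetilde M$. Comparing eigenvalues of $\Phi$ gives $\mf(M)\leq\mf'$.

Conversely, suppose that $\mf(M)\leq\mf'$. By the proof of lemma \ref{lem:retract}, $(M,\alpha)$ lies in $\widetilde C$ if and only if $f(M,\alpha)$ lies in $Z^\nu$. By lemma \ref{lem:spherical}, this depends only on $\mf(M)$ and not on $\psi$. We may therefore assume that $\psi(t)=qt$ and that $\Phi$ is semisimple.

Such modules are nilpotent representations of a disjoint union of cyclic quivers. By Kempken's theorem \cite{Kem}, the closure order on their orbits is given by the ranks of paths, which is our order $\leq$. The set of $M$ with $(M,\alpha)\in\widetilde C$ is closed and stable under conjugation. It contains the module $\bigoplus_i\FF[t]/(t^{\mu_i})$ with $\Phi=\bigoplus_i\alpha_i\psi$, which visibly lifts and has multisegment $\mf'$. So it contains $M$.
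\end{proof}

\section{Connectedness -- proofs}\label{sec:conn}

\subsection{The unipotent case.}

\begin{lemma}\label{lem:char0}
The generic fibre of $Z_w$ is unibranch.
\end{lemma}
\begin{proof}
Over $\Ebar$ we may change the coordinate $t$ so that $\psi(t)=qt$, because $q$ is not a root of unity. Let $y$ be an $\Ebar$-point, and consider its deformations in $\Yc$ over artinian local $\Ebar$-algebras $A$. Choose a representative $\beta$ of each class meeting the $x_j$, and let $V_\beta$ be the generalised eigenspace of $\Phi$ in $V$. It is finite free over $A$, and $V=\bigoplus_\beta V_\beta((t))$.

Stable lattices are graded for the decomposition into the spaces $t^aV_\beta$, and $L_j\cap t^aV_\beta=t^a(L_{j-an}\cap V_\beta)$. So deforming a stable chain is the same as deforming a stable complete flag in each $V_\beta$. Take logarithms of $\beta^{-1}\Phi$. It follows that, for $N$ large and up to formal variables coming from choices of bases, $\widehat\Yc_y$ is a completion of $\widetilde{\mathfrak g}\times_{\mathfrak g}\widetilde{\mathfrak g}$. Here $\mathfrak g=\prod_\beta\mathfrak{gl}(V_\beta)$ and $\widetilde{\mathfrak g}$ is the Grothendieck resolution.

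The irreducible components of this fibre product are indexed by the permutation relating the two sequences of eigenvalues, and they are normal \cite[\S2.2 and theorem 2.3.6]{BHS}. So at most one component of $\widehat\Yc_y$ satisfies $x(L')=x(L)w$. As $\widehat Z_{w,y}$ is a union of such components, it is irreducible.
\end{proof}

For $y=(\gamma,L,L')\in\Yc(\FF)$, let $\Tc(y)$ be the space of stable deformations of $L'$ to $\FF[\epsilon]$, with $\gamma$ and $L$ fixed, along which the following are constant:
\begin{itemize}
\item the sequence $x(L')$;
\item the characteristic polynomials of $\Phi+ct^e$ on $L_i/L'_j$, for all $c\in\FF$ and $i\ll j$.
\end{itemize}
On $Z_w$ these quantities are functions of $x(L)$, as one sees at the generic point by filtering by $L$. So if $y\in Z_w$, then $\Tc(y)$ contains the tangent space to the fibre of $Z_w\to\Bc$.

\begin{lemma}\label{lem:tangent}
Let $x\in T(\FF)$, and suppose that exactly one pair among $x_1,\dots,x_n$ lies in a common class. Then $\dim\Tc(y)\leq1$ on a dense open subset of the fibre of $\Yc_v$ over $x$.
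\end{lemma}
\begin{proof}
Let $\psi_c(t)=c^{-1}\psi(ct)$, so that $\psi_0(t)=qt$. As $c$ varies, the fibres in question form an irreducible family over the affine line. Its members with $c\neq0$ are all isomorphic, compatibly with $\Tc$, and $\dim\Tc$ is upper semicontinuous. So it suffices to find one point with $\dim\Tc\leq1$ when $\psi(t)=qt$.

Start from the diagonal point. Put $z=t^e$, and choose a representative $\beta$ of each class. The eigenspace $V_\beta$ is a vector space over $\FF((z))$, and $V$ is the direct sum of the $t^aV_\beta$ for $0\leq a<e$. One of the $V_\beta$ has dimension two, and the others have dimension one.

On the two-dimensional $V_\beta$, the chains $L$ and $L'$ define two edges of the Bruhat--Tits tree. Choose an apartment that meets the first edge and contains exactly one vertex of the second. Let $g\in GL(V_\beta)$ have eigenvalues $1$ and $1+z$ on the two lines defining this apartment. It fixes exactly the vertices at distance at most one from the apartment. Extend $g$ linearly over $\FF((t))$, by the identity on the other classes, and replace $\Phi$ by $\Phi g$. Both chains remain stable and $x$ is unchanged. This is our point $y$.

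An element of $\Tc(y)$ respects the decomposition of $V$, and so is determined by the chains that it induces on the $V_\beta$. Consider the two-dimensional one. Let $\Lambda=L'_j\cap V_\beta$ represent the vertex off the apartment. Then $g$ is not scalar on $\Lambda/z\Lambda$. The intermediate lattice of the chain is the sum of $z\Lambda$ and $(\Phi-\beta)\Lambda$. This remains true in the deformation, since $x(L')$ is constant. So the deformation is determined by that of $\Lambda$.

Put $\xi=g-1$ and $\eta=g-1-z$. The lattice $\Lambda$ is free of rank one over
\[B=\FF[[z]][g]=\FF[[\xi,\eta]]/(\xi\eta).\]
Its stable deformations are therefore the lattices $\Lambda_\epsilon=(1+\epsilon h)\Lambda[\epsilon]$, where
\[h=(h_1,h_2)\in\big(\FF((\xi))\times\FF((\eta))\big)/B.\]
On $V_\beta$ we have $\Phi=\beta(1+\xi)$ and $\Phi-\beta t^e=\beta(1+\eta)$. So the characteristic polynomials of $\xi$ and $\eta$ on the quotient of a large fixed lattice by $\Lambda_\epsilon$ must be constant.

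Let $\widetilde B=\FF[[\xi]]\times\FF[[\eta]]$, and take the large lattice to be $z^{-m}\widetilde B\Lambda$. As $\xi$ kills $\widetilde B/B$ and the second factor of $\widetilde B$, its characteristic polynomial is
\[U^{m+1}\big(U^m+\epsilon\,U^mh_1^-(U)\big),\]
where $h_1^-$ is the polar part of $h_1$. Hence $h_1^-=0$, and likewise $h_2^-=0$. So $h$ lies in $\widetilde B/B$, which has dimension one. On a one-dimensional $V_\beta$, the same computation with $B=\FF[[z]]$ and $\Phi+t^e=\beta+z$ shows that the deformation is trivial.
\end{proof}

\begin{lemma}\label{lem:codim2}
The scheme $Z_w$ is unibranch at all points of codimension at most two.
\end{lemma}
\begin{proof}
Suppose first that $y\in Z_w(\FF)$ and that $x_1,\dots,x_n$ lie in distinct classes. By lemma \ref{lem:split}, $V$ splits over $\widehat\Bc$ into summands of rank one, and every stable lattice splits accordingly. In each summand, $L'_j$ is a fixed power of $t$ times $L_0$. This holds at the generic points of $\widehat Z_{w,y}$, and hence on that reduced scheme. So $\widehat Z_{w,y}\to\widehat\Bc$ is a closed immersion, and by dimension it is an isomorphism.

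Such points are dense in every component of the special fibre. With lemma \ref{lem:char0}, this shows that $Z_w$ is unibranch in codimension at most one.

A point of codimension two that is not covered by these arguments is the generic point of a hypersurface $x_i=q^ax_j$ in some $\Yc_{v,\FF}$. By lemma \ref{lem:tangent}, the closed points $y$ with $\dim\Tc(y)\leq1$ are dense in this hypersurface. At such a point, the completed local ring of $Z_w$ is a quotient of a power series ring in one variable over that of $\Bc$. So the components of $\widehat Z_{w,y}$ are hypersurfaces in a regular local scheme. Any two of them would meet in codimension one, which we have just excluded.
\end{proof}

\begin{proposition}\label{prop:unibranch}
The schemes $Z_w$, and the schemes $C_\tau$ for unipotent $\tau$, are unibranch at all of their $\FF$-points and $\Ebar$-points.
\end{proposition}
\begin{proof}
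For $Z_w$ we need only treat $\FF$-points, and we use induction on length. The result is clear in length zero. Assume it for $w$, let $ws>w$, and put $Y=Y_{w,s}$. By Grothendieck's theorem, all completions of $Y$ are well connected.

Suppose that $\widehat Z_{ws,y}$ is reducible. Let $S_1$ be one component and let $S_2$ be the union of the others. By lemma \ref{lem:codim2}, $S_1\cap S_2$ has codimension at least three. As $Y$ embeds in a $\PP^1$-bundle over $Z_{ws}$, the preimage of $S_1\cap S_2$ has codimension at least two. Removing it cannot disconnect a well connected scheme. This contradicts lemma \ref{lem:proper}, which applies by lemma \ref{lem:flop} and proposition \ref{prop:points}(2).

Now let $(M,\alpha)\in\widetilde C(\Bbbk)$, and choose $w$ as in section \ref{sec:unip}. The map $Z_w\to Z^\nu$ is a proper surjection of integral schemes. Its fibre over $f(M,\alpha)$ is connected by lemma \ref{lem:spherical}. By lemma \ref{lem:proper}, the completion of $Z^\nu$ at this point is irreducible. It maps onto the completion of $\widetilde C$ at $(M,\alpha)$, by lemma \ref{lem:retract}. That in turn maps onto the completion of $C_\tau$, because the fibres of $\widetilde C\to C_\tau$ are permuted transitively.
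\end{proof}

\subsection{Principal types.}
We return to $\psi(t)=(1+t)^q-1$.

\begin{proposition}\label{prop:add}
Let $\Vc$ be either
\begin{enumerate}
\item[(a)] $C_\tau$, with $\tau$ as in theorem \ref{thm:components}(1); or
\item[(b)] $U_{\tau_0}$.
\end{enumerate}
For every $y\in\Vc(\FF)$, the scheme $\widehat\Vc_y[1/l]$ is connected. Moreover, $\widehat\Vc_y$ is irreducible in case (a) and well connected in case (b).
\end{proposition}
\begin{proof}
We first check that the second sentence follows from the first. In case (a), decomposing by the eigenvalues of $\sigma$ exhibits $\Vc_E$ as a fibre bundle over a smooth base. The fibre is a product of twists of the generic fibres of unipotent types. So $\Vc_E$ is unibranch by proposition \ref{prop:unibranch}, and the components of $\widehat\Vc_y[1/l]$ are disjoint. In case (b), $\Vc_E$ is Cohen--Macaulay, so the local rings of $\widehat\Vc_y[1/l]$ are connected in codimension one \cite{Har}.

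We prove the first sentence by induction on $n$. If only one eigenvalue of $\sigma$ occurs in case (a), or if $n=1$, we twist it to be $1$ and use proposition \ref{prop:unibranch}. Otherwise, in case (a), let $\zeta$ be an eigenvalue whose Jordan blocks all have size one, and let $k$ be its multiplicity. In case (b), let $\zeta$ be any eigenvalue and let $k=1$. Let $\Vc'$ be the scheme of the same kind, in dimension $n-k$, obtained by removing $k$ copies of $\zeta$.

Let $Y$ classify a module $M=A^n$, a $\Phi$-stable direct summand $M'$ of rank $k$ on which $\sigma=\zeta$, and a point of $\Vc'$ above $M/M'$. The only relation to be imposed is the off-diagonal block of $\Phi t=\psi(t)\Phi$. So $Y$ is locally defined by $k(n-k)$ equations in a scheme that is smooth over $\Vc'$ and has dimension $n^2+1+k(n-k)$.

\emph{Step 1: the completions of $Y$ have connected generic fibres.}
Over $\FF$ there are finitely many conjugacy classes of pairs $(t,M')$ with $t$ nilpotent and $M'\subset\ker t$. Each is represented by a sum of Jordan blocks, with $M'$ the sum of some of their socles. For each pair, the possible $\Phi$ form a torsor under its connected stabiliser. So the triples $(t,M',\Phi)$ form finitely many irreducible strata of dimension $n^2$, and the separated modules are dense and open in each.

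The scheme $Y_\FF$ is finite over the space of triples. Thus $Y$ has the expected dimension $n^2+1$ and has no component in the special fibre, and separated points are dense in $Y_\FF$. By induction and Grothendieck's theorem, the completions of $Y$ are well connected.

Let $y'\in Y(\FF)$ be separated. By lemma \ref{lem:split}, a dense set of $\Obar$-points of $\widehat Y_{y'}$ consists of direct sums of modules $M(f_c,u_c)$, indexed by classes $c$. The polynomials $f_c$, the submodule $M'$ and the point of $\Vc'$ are determined by $y'$ and the $u_c$. All such sums, with all choices of basis, form a family in $Y$ over a power series ring. So $\widehat Y_{y'}$ is irreducible.

It follows that $Y$ is unibranch at the generic points of $Y_\FF$. Hence, in any completion of $Y$, two components that meet in codimension one also meet in the generic fibre. This proves step 1.

\emph{Step 2: descent to $\Vc$.}
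Forgetting $M'$ gives a proper map from $Y_{\mathrm{red}}$ onto $\Vc$, as may be checked on generic fibres. Let $Y^\circ$ be a connected component of its pullback to $\widehat\Vc_y$. Its closed fibre is connected, since the base is complete. By lemma \ref{lem:proper} and step 1, the image of $Y^\circ$ has connected generic fibre. It remains to examine the fibre over $y$. Let $M$ be the module given by $y$.

In case (a) two distinct eigenvalues of $\sigma$ occur, so $q\equiv1\bmod l$. The fibre is a product over the generalised eigenspaces $M_\alpha$ of $\Phi$. By theorem \ref{thm:exist}, each factor is the set of $\Phi$-stable points of a set $\Omega$ of subspaces $M'_\alpha\subset M_\alpha\cap\ker t$. These subspaces have a given dimension, and the Jordan type of $M_\alpha/M'_\alpha$ is required to be dominated by one of a given list of partitions.

The set $\Omega$ is closed. It is stable under the automorphisms of the $\FF[t]$-module $M_\alpha$. These act on $M_\alpha\cap\ker t$ through the full stabiliser of the flag cut out by the $t^jM_\alpha$. A closed subset of a Grassmannian that is stable under a parabolic subgroup is connected, and $\Phi$ preserves this flag. So the fibre is connected by lemma \ref{lem:fixed}, which completes case (a).

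In case (b), the line $M'$ is spanned by an eigenvector of $\Phi$ in $\ker t$. Its eigenvalue $\alpha$ must be a root of the polynomial that $y$ attaches to $\zeta$. By theorem \ref{thm:exist}, the requirement that $M/M'$ lie in $\Vc'$ imposes no further condition. Indeed, if $q\equiv1\bmod l$ we may use one group for each eigenvalue of $\Phi$. Otherwise $\tau_0$ is trivial, and we may use the unipotent type $\mf(M/M')$. So the fibre is a disjoint union of projective spaces, one for each $\alpha$. Let $Y_\alpha$ be the corresponding connected components of the pullback.

If $q\equiv1\bmod l$, every lift in $\widehat\Vc_y$ has a line on which $\sigma=\zeta$ and $\Phi$ reduces to $\alpha$. So each $Y_\alpha$ maps onto $\widehat\Vc_y$, and we are done. Otherwise, take a lift of $M$ of unipotent refined type $\mf(M)$. The eigenvalues of $\Phi$ on its $\ker t$ reduce to those on $\ker t\subset M$. So this lift lies in the image of every $Y_\alpha$. These images cover $\widehat\Vc_y$ and have connected generic fibres, so $\widehat\Vc_y[1/l]$ is connected.
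\end{proof}

\end{document}
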